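\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ang}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\title[Shifted convolutions on $GL(3)$]{Square-root cancellation in averaged shifted convolutions on $GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate smooth sums of $\lambda_1(a_1)\lambda_2(a_2)\lambda_3(a_3)$ over the solutions of $a_1+a_2+a_3=0$ of size $X$, where the $\lambda_i$ are the Hecke eigenvalues of level one cusp forms on $GL(2)$, $GL(3)$ and $GL(r)$. The circle method stops at $X^{3/2}$. For $r=3$ we prove the bound $X^{1+\epsilon}$, which is square-root cancellation for the $GL(3)\times GL(3)$ shifted convolution averaged against a $GL(2)$ form. For $r=4,5$ we save a power over $X^{3/2}$, and we prove square-root cancellation for a completed sum. The results are unconditional. The proofs use the maximal parabolic Eisenstein series of every weight on $GL(3)$, and the residual spectrum of $GL(4)$ and $GL(6)$.
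\end{abstract}

\maketitle

\section{Introduction}
On $GL(2)$, a shifted convolution of Hecke eigenvalues is a Fourier coefficient of a product of two automorphic forms, and one estimates it by expanding that product spectrally. Vinogradov and Takhtadzhyan \cite{VT} took up the Eisenstein series for $SL(3,\Z)$ with a binary additive problem in view. Buttcane \cite{But} has since made the continuous spectrum of $SL(3,\Z)\backslash SL(3,\R)$ explicit in every weight. Progress on shifted convolutions has nevertheless come from other directions. Munshi's bound for $GL(3)\times GL(2)$ \cite{Mun} uses the circle method. For $GL(3)\times GL(3)$, power savings are known only after averaging over the shift; see Baier, Browning, Marasingha and Zhao \cite{BBMZ} for the ternary divisor function and Pal and Pal \cite{PP} for cusp forms.

We consider the average of the shift against a $GL(2)$ form. By a cusp form on $GL(n)$ we mean a cuspidal automorphic representation of $PGL(n)$ over $\Q$ which is unramified at every prime. Nothing is assumed at the real place. Let $\pi_1,\pi_2,\pi_3$ be cusp forms of degrees $(n_1,n_2,n_3)=(2,3,r)$. Write $A_i(m_1,\ldots,m_{n_i-1})$ for their Hecke eigenvalues, extended evenly to negative arguments, and put $\lambda_i(m)=A_i(m,1,\ldots,1)$. For $V\in C_c^\infty((\R^\times)^3)$ and $X\ge1$, set
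\begin{equation}\label{eq:S}
S(X)=\sum_{\substack{a\in\Z^3\\a_1+a_2+a_3=0}}\lambda_1(a_1)\lambda_2(a_2)\lambda_3(a_3)V(a/X).
\end{equation}
With $a_1=h$ and $a_2=n$, this is a smooth sum of $\lambda_1(h)\lambda_2(n)\lambda_3(n+h)$ having about $X^2$ terms.

Write \eqref{eq:S} as the integral of a product of three exponential sums. Wilton's bound for the first and Parseval's identity for the others give
\begin{equation}\label{eq:barrier}
S(X)\ll X^{3/2+\epsilon};
\end{equation}
compare L\"u \cite{Lu}. Harun and Singh \cite{HS} study the case $r=3$ by the circle method, allowing shorter ranges of $h$. Hulse, Kuan, Lowry-Duda and Walker \cite{HKLW} treat three $GL(2)$ forms spectrally. As far as we know, the exponent in \eqref{eq:barrier} has not been lowered for any $r\ge3$. It is the square-root barrier of the circle method, being what square-root cancellation in all three exponential sums would give. The barrier can be real: for three forms on $GL(2)$, the equidistribution of long horocycles produces a main term equal to $X^{3/2}$ times a triple product.

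Our goal is to pass this barrier for the triples $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$. Put $N=3,4,6$ in the respective cases. Then one of the $n_i$ equals $N-1$, the other two divide $N$, and
\begin{equation}\label{eq:cover}
\text{every $j$ with $2\le j\le N-1$ is divisible by exactly one of $n_1,n_2,n_3$.}
\end{equation}

In section \ref{sect:Whitt}, we place two of the $\pi_i$ in the discrete spectrum of $GL(N)$ and integrate the constant term of their product against the third. Because of \eqref{eq:cover}, only two of the three forms oscillate at each step of the Fourier expansion until the last. The last step gives the equation $a_1+a_2+a_3=0$. The result is a completed form of $S(X)$, containing some auxiliary variables.

In section \ref{sect:Inc}, we bound the completed sum by Bessel's inequality for incomplete Eisenstein series. A sieve then removes the auxiliary variables, at the cost of most of the saving.

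In section \ref{sect:Max}, we show that for $r=3$ the auxiliary variable can be removed at no cost. A computation on the building of $PGL(3,\Q_p)$ converts the sieve into an Euler product of level one. We bound this product just outside the critical strip, and carry the bound inward using the functional equation of \cite{But}.

The outcome is as follows. Implied constants may depend on the $\pi_i$, $V$ and $\epsilon$.

\begin{thm}\label{thm:main}
For any cusp forms $\pi_1$ on $GL(2)$ and $\pi_2,\pi_3$ on $GL(3)$, we have
\[ S(X)\ll X^{1+\epsilon}. \]
\end{thm}

\begin{thm}\label{thm:higher}
There is an absolute constant $\delta>0$ such that $S(X)\ll X^{3/2-\delta}$ for $r=4$ and $r=5$.
\end{thm}

To describe the completed sum, let $m=(m_2,\ldots,m_{N-1})\in\N^{N-2}$, and put $M=\prod_j m_j$ and $\ang{m}=\prod_j m_j^j$. For $r=3,4,5$ respectively, let $B(a,m)$ be
\begin{gather*}
\lambda_1(a_1)\,A_2(a_2,m_2)\,A_3(a_3,m_2),\\
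\lambda_1(a_1)\lambda_1(m_3)\,A_2(a_2,m_2)\,A_3(a_3,m_2,m_3),\\
\lambda_1(a_1)\lambda_1(m_3)\lambda_1(m_5)\,A_2(a_2,m_2)A_2(m_4,m_5)\,A_3(a_3,m_2,m_3,m_4).
\end{gather*}
Define
\[ T(m)=\frac{\ang{m}}{M}\sum_{a_1+a_2+a_3=0}B(a,m)\,V\Bigl(\frac{\ang{m}a}{X}\Bigr), \]
so that $T(1,\ldots,1)=S(X)$.

\begin{thm}\label{thm:complete}
There is an absolute constant $A$ such that, for $r=3,4,5$ and every squarefree $q\ge1$,
\[ \sum_{m:\,(M,q)=1}T(m)\ll q^AX. \]
\end{thm}

No form of the Ramanujan conjecture is assumed. We obtain nothing for an individual shift $h$, and nothing for triples such as $(3,3,3)$ or $(2,4,4)$, where \eqref{eq:cover} has no analogue.

A note on sources: The unfolding and the choice of local data adapt the Rankin--Selberg theory of Jacquet, Piatetski-Shapiro and Shalika \cite{JS,Jac}. Triple products containing residual representations appear in Ginzburg's classification of Eulerian integrals \cite{Gin}; the integrals here are not Eulerian. The sizes $N=3,4,6$ are those attached to the affine diagrams $E_6,E_7,E_8$ in the Deligne--Simpson problem \cite{Kos}. Completing a sum and then sieving is a familiar step in the theory of multiple Dirichlet series \cite{DGH}. Finally, if $\lambda_1$ is replaced by a divisor function, the case $r=3$ is related to the sixth moment of Dirichlet $L$-functions. There one gets past the large sieve by switching divisors \cite{CIS,CLMR}, which cannot be done for a cusp form.

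\section{Background}
\subsection{Groups, spaces and characters}
Let $G_j=GL(j)$, embedded in the upper left corner of $G_N$. In particular, a scalar $a\in G_1$ stands for $\diag(a,1,\ldots,1)$. Let $U_j$ be the group of matrices
\[ u_j(x)=\begin{pmatrix}I_j&x\\&1\end{pmatrix}\in G_{j+1}. \]
Then $P_{j+1}=G_jU_j$ is the mirabolic subgroup of $G_{j+1}$, and $\cU_j=U_1\cdots U_{j-1}$ is the upper unipotent subgroup of $G_j$. The modular character of the Borel subgroup of $G_j$ is $\delta_j(t)=\prod_l|t_l|^{j+1-2l}$, and $e_j=(0,\ldots,0,1)$ is a row of length $j$.

We write $\A$ for the adeles of $\Q$, $\psi$ for the standard character of $\Q\backslash\A$, and $[H]=H(\Q)\backslash H(\A)$. Unipotent quotients have volume one, as do the groups of $\Z_p$-points. Right translation is denoted by $\rho$, and $K$ is the standard maximal compact subgroup of $G_N(\A)$. Automorphic forms are smooth and of uniform moderate growth, but need not be $K$-finite. A vector is called unramified if it is fixed by the $\Z_p$-points for every $p$.

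\subsection{Hecke eigenvalues}
Let $\pi$ be a cusp form on $GL(n)$. The eigenvalues $A(m_1,\ldots,m_{n-1})$ are multiplicative, vanish at non-integral arguments, and are Schur polynomials in the Satake parameters at prime powers. By Shintani's formula \cite{Shi}, the normalized unramified Whittaker function at a diagonal matrix $t$ of powers of $p$ is
\begin{equation}\label{eq:Shintani}
\delta_n^{1/2}(t)\,A(t_1/t_2,\ldots,t_{n-1}/t_n).
\end{equation}

We use three estimates. First, by Jacquet and Shalika \cite{JS},
\begin{equation}\label{eq:RS}
\sum_{m_1,\ldots,m_{n-1}\ge1}\frac{|A(m_1,\ldots,m_{n-1})|^2}{(m_1m_2^2\cdots m_{n-1}^{n-1})^{1+\epsilon}}<\infty.
\end{equation}
Second, the Satake parameters at $p$ have modulus at most $p^{7/64}$ for $n=2$ and at most $p^{5/14}$ for $n=3$. This is due to Kim and Sarnak; see \cite[Theorem 1]{BB}. Third, for $n=2$ we have Wilton's bound \cite{Wil}, \cite[Theorem 8.1]{Iwa}: uniformly in $\alpha\in\R$,
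\begin{equation}\label{eq:Wilton}
\sum_{a\le Y}\lambda(a)e^{2\pi ia\alpha}\ll Y^{1/2+\epsilon}.
\end{equation}

\subsection{The residual spectrum}\label{sect:Speh}
To a cusp form $\pi$ on $GL(n)$ and an integer $k\ge1$ is attached the Speh representation $\Pi(\pi,k)$. It is an irreducible, square-integrable automorphic representation of $PGL(nk)$, unramified at every prime, and $\Pi(\pi,1)=\pi$. We need the following facts \cite{MW89}.
\begin{enumerate}
\item[(R1)] Its constant term along the standard parabolic of type $(l,nk-l)$ is zero unless $n\mid l$.
\item[(R2)] The constant term along the parabolic of type $(n,\ldots,n)$ embeds it in the normalized induction of
\[ \pi|\det|^{\frac{1-k}2}\otimes\pi|\det|^{\frac{3-k}2}\otimes\cdots\otimes\pi|\det|^{\frac{k-1}2}. \]
\item[(R3)] Its component at $p$ is a subquotient of a representation parabolically induced from $n$ characters of $G_k(\Q_p)$.
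\end{enumerate}
The third follows from the second by comparing Satake parameters.

\section{The Whittaker functions}\label{sect:Whitt}
When $n_i\mid N$, put $\Pi_i=\Pi(\pi_i,N/n_i)$. When $n_i=N-1$, put $\Pi_i=\pi_i$, and extend its forms to $P_N(\A)$ so that they are left invariant under $U_{N-1}(\A)$. Forms $\varphi_i\in\Pi_i$ are then functions on $P_N(\Q)\backslash P_N(\A)$ for all three $i$.

By \eqref{eq:cover}, we may choose $\theta_{i,j}\in\{0,\pm1\}$ for $1\le j\le N-1$, vanishing exactly when $n_i\mid j$, such that
\[ \theta_{i,1}=1,\qquad \theta_{1,j}+\theta_{2,j}+\theta_{3,j}=0\quad(j\ge2). \]
Let $\psi_i(u)=\psi(\sum_j\theta_{i,j}u_{j,j+1})$ on $\cU_N$, and define
\[ \varphi_i^{(j)}(g)=\int_{[U_{j+1}\cdots U_{N-1}]}\varphi_i(ug)\overline{\psi_i(u)}\,du,\qquad 0\le j\le N-1. \]
This function is left invariant under $P_{j+1}(\Q)$. We have $\varphi_i^{(N-1)}=\varphi_i$, and $W_i=\varphi_i^{(0)}$ is a possibly degenerate Whittaker function.

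\subsection{The unramified values}
When $n_i\mid N$, the function $W_i$ is the Whittaker coefficient, on the Levi subgroup, of the constant term in (R2). In all cases, therefore, the map $\varphi_i\mapsto W_i$ is nonzero and factors into local pieces. We normalize the unramified pieces to be $1$ at the identity.

Let $t=\diag(t_1,\ldots,t_{N-1},1)$ consist of powers of $p$, and put $m_j=t_j/t_{j+1}$. By (R2) and \eqref{eq:Shintani},
\begin{equation}\label{eq:unram}
W_{i,p}(t)=\prod_{j=1}^{N-1}|t_j|_p^{\kappa_{i,j}}\prod_{0\le l<\lfloor N/n_i\rfloor}A_i(m_{ln_i+1},\ldots,m_{ln_i+n_i-1}),
\end{equation}
where
\[ \kappa_{i,j}=\begin{cases}\frac12(N-N/n_i)-j+\lceil j/n_i\rceil&\text{if }n_i\mid N,\\ \frac12N-j&\text{if }n_i=N-1.\end{cases} \]
In each of the three cases $\sum_i\kappa_{i,1}=N-\frac12$. Also, $\kappa_{i,j}-\kappa_{i,j+1}$ is $0$ if $n_i\mid j$ and is $1$ otherwise. Hence \eqref{eq:cover} gives
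\begin{equation}\label{eq:exponents}
\prod_{i,j}|t_j|^{\kappa_{i,j}}=|t_1|\,|\det t|^{1/2}\,\delta_{N-1}(t).
\end{equation}

\subsection{Fourier expansions}
Consider the Fourier expansion of $\varphi_i^{(j)}$ along $[U_j]$. The nontrivial characters of $[U_j]$ form a single orbit under $G_j(\Q)$, with stabilizer $P_j(\Q)$.

If $n_i\nmid j$, the zeroth coefficient vanishes, by (R1) or by cuspidality.

If $n_i\mid j$, all other coefficients vanish. For $n_i=N-1$ this holds by definition. For a Speh representation it is contained in \cite{JL}, and may be seen as follows. A nontrivial coefficient would involve nontrivial characters on the $n_i$ consecutive groups $U_j,\ldots,U_{j+n_i-1}$. Some iterated Bernstein--Zelevinsky derivative of $\Pi_{i,p}$ would then have a nonzero derivative of order greater than $n_i$. This contradicts (R3) and the Leibniz rule \cite{BZ}, since a character has no derivative of order greater than one.

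Thus for $j\ge2$ one factor is constant along $U_j$, and Parseval's identity for the other two gives
\begin{equation}\label{eq:step}
\int_{[U_j]}\prod_i\varphi_i^{(j)}(ug)\,du=\sum_{\gamma\in P_j(\Q)\backslash G_j(\Q)}\prod_i\varphi_i^{(j-1)}(\gamma g).
\end{equation}
For $j=1$ all three factors have mean zero, and
\begin{equation}\label{eq:laststep}
\int_{[U_1]}\prod_i\varphi_i^{(1)}(ug)\,du=\sum_{\substack{a\in(\Q^\times)^3\\a_1+a_2+a_3=0}}\prod_iW_i(a_ig).
\end{equation}

Let $\mathcal S$ be the Fr\'echet space of smooth $w$ on $(0,\infty)$ such that every $(y\partial_y)^kw$ decays faster than any power of $y$ at $0$ and $\infty$. For $v=\varphi_1\otimes\varphi_2\otimes\varphi_3\otimes w$, define
\[ I(v,X)=\int_{[G_{N-1}]}\int_{[U_{N-1}]}(\varphi_1\varphi_2\varphi_3)(ug)\,w(X|\det g|)\,|\det g|^{-1/2}\,du\,dg. \]
We apply \eqref{eq:step} for $j=N-1,\ldots,2$, each time unfolding the sum over $\gamma$ and then integrating over $[U_{j-1}]$. After \eqref{eq:laststep} we reach
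\begin{equation}\label{eq:unfolded}
I(v,X)=\sum_a\int_{\cU_{N-1}(\A)\backslash G_{N-1}(\A)}\prod_iW_i(a_ig)\,w(X|\det g|)\,|\det g|^{-1/2}\,dg,
\end{equation}
where $a$ runs over the triples in \eqref{eq:laststep} modulo $\Q^\times$.

\subsection{Absolute convergence}\label{sect:conv}
The integrand at step $j$ is $\prod_i\varphi_i^{(j)}(g)$ times a function of $|\det g|$. By reduction theory for $G_j$, the domain is covered by elements $g=utk$, with $u$ in a compact subset of $\cU_{j+1}(\R)$ and $k\in K$. Here the real part of $t$ is $\diag(y_1,\ldots,y_N)$, with $y_1\gg\cdots\gg y_j$ and $y_N=1$. The finite part of $t$ has consecutive ratios $m_l\in\Q_{>0}$, with $m_l=1$ for $l\le j$.

Given $l$, choose $i$ with $n_i\nmid l$. If $l>j$, then $\varphi_i^{(j)}$ transforms by a nontrivial character of the $l$-th simple root subgroup. It therefore decays rapidly in $y_l/y_{l+1}$, and vanishes unless $m_l$ has bounded denominator. If $l\le j$, then $\varphi_i^{(j)}$ has mean zero along the unipotent radical of type $(l,j+1-l)$ in $G_{j+1}$. It therefore decays rapidly in $y_l/\max(y_{l+1},y_{j+1})$; see \cite[I.2.10]{MW95}. Both statements hold up to a fixed power of the height $\|g\|$. So for some $C$ and all $A$,
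\[ \prod_i\varphi_i^{(j)}(g)\ll_A\Delta^{-A}\|g\|^C,\qquad \Delta=1+\sum_{l<N}\frac{y_l}{\max_{l'>l}y_{l'}}. \]
Now $y_l\le\Delta^N$ for all $l$, and $|\det g|=\prod_ly_l\big/\prod_lm_l^l$. Hence $\|g\|$ is bounded by a power of $\Delta(1+|\det g|^{-1})$ on the support of the integrand. The decay of $w$ now gives absolute convergence at every step. The same argument applies to \eqref{eq:unfolded}, since each $W_i$ also decays in the first simple root.

Let $\cV$ be the completed projective tensor product of $\mathcal S$ and the smooth representations $\Pi_{i,\infty}$. The constants above are bounded by continuous seminorms. For fixed finite components, both sides of \eqref{eq:unfolded} therefore extend continuously to $\cV$.

\subsection{The local integrals}
Let $F$ be $\R$ or $\Q_p$. For local data $v=W_1\otimes W_2\otimes W_3\otimes w$ and $a_1+a_2+a_3=0$, put
\[ J_j(v;a)=\prod_i|a_i|^{-\kappa_{i,1}}\int_{\cU_j(F)\backslash G_j(F)}\prod_iW_i(a_ig)\,w(|\det g|)\,|\det g|^{j-N+\frac12}\,dg. \]
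At the real place these extend continuously to $\cV$, by the estimates just used. By the product formula, each term of \eqref{eq:unfolded} is an iterated integral of the $J_{N-1}$.

Suppose the data are unramified at every prime. By \eqref{eq:unram} and \eqref{eq:exponents}, the finite places give a sum over $m_1\in\Q_{>0}$ and $m\in\N^{N-2}$, with coefficient $B(m_1a,m)/(m_1M)$. At the real place, translate $g$ on the left by $y=m_1\ang{m}/X\in G_1(\R)$. By \eqref{eq:exponents} again, the real integral is $yJ_{N-1}(v_\infty;ya)$. Since $m_1a$ runs over the rational solutions modulo $\pm1$, we find
\begin{equation}\label{eq:identity}
2X\,I(v,X)=\sum_m\frac{\ang{m}}M\sum_{a_1+a_2+a_3=0}B(a,m)\,J_{N-1}\Bigl(v_\infty;\frac{\ang{m}a}X\Bigr).
\end{equation}

\subsection{Test vectors}
Let $2\le j\le N-1$, and let $\Phi(x)=\int\widehat\Phi(y)\psi(xy)\,dy$ be a Schwartz function on $F^j$. Let $\Theta_\Phi$ be the operator $\int\widehat\Phi(y)\rho(u_j(y))\,dy$, acting on the factor with $\theta_{i,j}=1$. It multiplies the integrand of $J_j$ by $\Phi(e_jg)$.

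Let $b(x)\in G_j(F)$ be the identity matrix with its last row replaced by $x$. In the coordinates $g=hb(x)$ with $h\in G_{j-1}(F)$, the invariant measure is $c|\det g|^{-1}dh\,dx$. Here $c=(1-p^{-j})^{-1}$ when $F=\Q_p$. Therefore
\begin{equation}\label{eq:descent}
J_j(\Theta_\Phi v;a)=c\int_{F^j}\Phi(x)|x_j|^{j-N-\frac12}J_{j-1}(\rho(b(x))v;a)\,dx,
\end{equation}
where $b(x)$ acts diagonally, and on $w$ through $|\det|$.

Take $F=\R$. The $b(x)$ with $x_j>0$ form a Lie group acting smoothly on $\cV$. By the theorem of Dixmier and Malliavin \cite{DM}, every vector of $\cV$ is a finite sum of vectors $\int f(x)\rho(b(x))v\,dx$, with $f$ smooth and compactly supported. So \eqref{eq:descent} shows that $J_{j-1}(\cV)\subset J_j(\cV)$.

It remains to examine $J_1$. We have
\[ J_1(v;a)=\int_{\R^\times}H_v(ya,|y|)\,|y|\,d^\times y,\qquad H_v(z,t)=w(t)\prod_i|z_i|^{-\kappa_{i,1}}W_i(z_i). \]
Every $H\in C_c^\infty((\R^\times)^3\times(0,\infty))$ is some $H_v$. Indeed, after a partition of unity we may choose the $W_i$ to be nonzero on its support. Translating the $i$-th factor by $u_1(x_i)$ multiplies $W_i(z_i)$ by $\psi(x_iz_i)$, so Fourier inversion in $z$ produces $H$. Since $B(-a,m)=B(a,m)$, we may assume $V$ is even. Then $H(z,t)=V(z/t)w_0(t)/t$ gives $J_1=V$, for any $w_0\in C_c^\infty(0,\infty)$ with $\int w_0\,d^\times t=\frac12$.

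Now take $F=\Q_p$. Let $v_1$ be the unramified vector and put $k_j=3^{j-2}$. Define $v_j=\Theta_{\Phi_j}v_{j-1}$, where $\Phi_j$ is $c^{-1}p^{jk_j}$ times the indicator function of $e_j+p^{k_j}\Z_p^j$. The function $\widehat\Phi_j$ is supported on $p^{-k_j}\Z_p^j$ and has $L^1$-norm at most $p^{jk_j}$. By induction, $v_{j-1}$ is fixed by the principal congruence subgroup of level $p^{k_j}$. Hence \eqref{eq:descent} gives $J_{N-1}(v_{N-1})=J_1(v_1)$. The right side is exactly the part of the unramified integral with $p\nmid M$. Since $\sum k_j\le40$ and $\sum jk_j\le182$, this establishes the following.

\begin{prop}\label{prop:test}
Given $V$, there is $v_\infty\in\cV$ for which the right side of \eqref{eq:identity} is, term by term, $\sum_mT(m)$. For every squarefree $q$ there is a vector $v$ with real component $v_\infty$ such that, for all $X$,
\[ 2X\,I(v,X)=\sum_{(M,q)=1}T(m). \]
Its finite component is a linear combination of translates of the unramified vector by triples $(h_1,h_2,h_3)$. The coefficients have total mass at most $q^{182}$, and each $h_i^{\pm1}$ has entries in $q^{-40}\widehat\Z$.
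\end{prop}

\section{The incomplete Eisenstein series}\label{sect:Inc}
\subsection{The constant term}
Consider a pure tensor $v$ whose finite component is a translate of the unramified vector by $(h_1,h_2,h_3)$. Suppose each $h_i^{\pm1}$ has entries in $Q^{-1}\widehat\Z$. Let $\phi$ be the form on $G_{N-1}$, and let $\Xi$ be the product of the two forms on $G_N$.

We first bound $\Xi$. An element $g\in[G_N]$ determines a Euclidean lattice. Let $\alpha_l(g)\ge1$, for $1\le l<N$, be the ratios of its consecutive successive minima, and let $\alpha(g)$ be the largest. By (R1) and \cite[I.2.10]{MW95}, an unramified form in $\Pi_i$ is $O_A(\alpha_l(g)^{-A}\alpha(g)^C)$ whenever $n_i\nmid l$. Here $C$ depends only on $N$, because the form is square-integrable. Translation by $h_i$ changes each $\alpha_l$ by a factor of at most $Q^2$. No $l$ is divisible by both of the degrees involved, so we may use the $l$ with $\alpha_l=\alpha$. It follows that $\Xi$ and each of its derivatives are $O(Q^{C'})$, with $C'$ absolute.

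Identify $P_N$ with the parabolic of type $(N-1,1)$ in $PGL(N)$. For $f$ on $U_{N-1}(\A)G_{N-1}(\Q)\backslash PGL(N,\A)$, cuspidal on the Levi subgroup and of compact support in the determinant, form the incomplete Eisenstein series
\[ \sum_{\gamma\in P_N(\Q)\backslash PGL(N,\Q)}f(\gamma g). \]
Since $N\ge3$, the two blocks have different sizes. Langlands' inner product formula \cite[II.2.1]{MW95} then has a single term, and says that this map is a constant multiple of an $L^2$-isometry. Its adjoint sends $\Xi$ to the cuspidal part $\Xi_0$ of its constant term along $U_{N-1}$. Hence
\[ \int_K\int_{[G_{N-1}]}|\Xi_0(gk)|^2\,|\det g|^{-1}\,dg\,dk\ll\|\Xi\|_2^2. \]

Let $I_k$ be the integral $I(v,X)$ with $\Xi$ replaced by $\rho(k)\Xi$. By Cauchy--Schwarz,
\[ \int_K|I_k|^2\,dk\ll\|\Xi\|_2^2\,\|\phi\|_2^2\int_0^\infty|w(y)|^2\,d^\times y, \]
uniformly in $X$. The same holds for the derivatives of $I_k$ along $O(N,\R)$. Moreover, $I_k$ is invariant under the principal congruence subgroup of level $Q^2$. Sobolev's inequality on $O(N,\R)$ now bounds the value at $k=1$, and we obtain the following.

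\begin{prop}\label{prop:Bessel}
There are an absolute constant $C$ and a continuous seminorm $\nu$ on $\cV$ such that $|I(v,X)|\le Q^C\nu(v_\infty)$ for all $X>0$ and all finite components as above.
\end{prop}

Theorem \ref{thm:complete} follows from Propositions \ref{prop:test} and \ref{prop:Bessel}.

\subsection{The auxiliary variables}
Let $r=4$ or $5$, and take $m_4=m_5=1$ when $r=4$. Put $Y=X/\ang{m}$; then $T(m)=0$ unless $Y\gg1$. The Hecke relation
\[ A_2(a,m_2)=\sum_{d\mid(a,m_2)}\mu(d)A_2(a/d,1)A_2(1,m_2/d), \]
together with \eqref{eq:RS}, gives $\sum_{a\ll Y}|A_2(a,m_2)|^2\ll Y^{1+\epsilon}m_2^{5/7+\epsilon}$. We also have
\[ \sum_{a\ll Y}|A_3(a,m_2,\ldots,m_{r-1})|^2\ll Y^{1+\epsilon}R(m),\qquad R(m)=\sum_{a\ge1}\frac{|A_3(a,m_2,\ldots,m_{r-1})|^2}{a^{1+\epsilon}}. \]
Separate the variables in $V$ by Fourier inversion, and apply \eqref{eq:Wilton} and Parseval's identity as for \eqref{eq:barrier}. Bounding the remaining Hecke eigenvalues pointwise gives
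\[ T(m)\ll X^{3/2+2\epsilon}M^{-9/14+\epsilon}\bigl(m_5R(m)\ang{m}^{-1-\epsilon}\bigr)^{1/2}. \]
The quantity in parentheses is summable by \eqref{eq:RS}. Since $\frac9{14}-\frac18>\frac12$, Cauchy--Schwarz yields
\begin{equation}\label{eq:tail}
\sum_mM^{1/8}|T(m)|\ll X^{3/2+\epsilon}.
\end{equation}

Now write
\[ S(X)=\sum_q\mu(q)\sum_{m:\,q\mid M}T(m). \]
For squarefree $q$ we have $1_{q\mid M}=\sum_{q'\mid q}\mu(q')1_{(M,q')=1}$. So the terms with $q\le Q$ contribute $O(Q^{A+2}X)$, by Theorem \ref{thm:complete}. The other terms contribute $O(X^{3/2+\epsilon}Q^{-1/9})$, by \eqref{eq:tail} and the divisor bound. Taking $Q=X^{1/(4A+8)}$ proves Theorem \ref{thm:higher}.

\section{The maximal parabolic Eisenstein series}\label{sect:Max}
From now on $r=N=3$, and $\phi$ denotes an unramified form in $\pi_1$. Let $\Xi$ be a function on $[PGL(3)]$ which decays rapidly along with all its derivatives. For $\Re s>\frac12$, put
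\[ \cZ_s(\Xi,\phi)=\int_{[G_2]}\int_{[U_2]}\Xi(ug)\phi(g)\,|\det g|^{s-1/2}\,du\,dg. \]
We regard vectors of $\pi_2\otimes\pi_3$ as such functions, by multiplying the two factors. If $w(y)=\frac1{2\pi i}\int\widetilde w(s)y^s\,ds$, then
\begin{equation}\label{eq:Mellin}
I(\phi\otimes\Xi\otimes w,X)=\frac1{2\pi i}\int_{\Re s=1}\widetilde w(s)X^s\cZ_s(\Xi,\phi)\,ds.
\end{equation}

\subsection{Functional equation and convexity}
Let $\phi_m$ be the orthonormal basis of weight vectors in the unramified part of $\pi_1$, as in \cite[Section 5.1]{But}. Their sup-norms grow polynomially in the weight $m$. Let $\mathcal D^d$ be the Wigner matrix of dimension $2d+1$. Let $E^d(g,s)$ be the matrix-valued Eisenstein series of \cite[Section 5.2]{But}. Its $(m',m)$ entry is formed from the function
\[ ugk\mapsto\phi_{m'}(g)(\det g)^{\frac12+s}\mathcal D^d_{m',m}(k),\qquad u\in U_2(\R),\ g\in GL^+(2,\R),\ k\in SO(3,\R). \]
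For unramified $\Xi$ and $\Re s>\frac12$, unfolding gives
\begin{equation}\label{eq:EisUnfold}
\int_{SL(3,\Z)\backslash SL(3,\R)}\Xi(g)E^d_{m',m}(g,s)\,dg=c\int_{SO(3,\R)}\cZ_s(\rho(k)\Xi,\phi_{m'})\mathcal D^d_{m',m}(k)\,dk,
\end{equation}
where $c>0$ depends only on the measures.

We take the following from \cite[Sections 3.6 and 5.3--5.8]{But}. The function $L(1+3s,\pi_1)E^d(g,s)$ is entire. For each fixed $d$, it has polynomial growth in $g$ and $s$ on vertical strips. It satisfies
\begin{equation}\label{eq:FE}
L(1+3s,\pi_1)E^d(g,s)=L(3s,\pi_1)\,\mathcal M^d(s)\,E^d({}^tg^{-1},-s).
\end{equation}
Here $\mathcal M^d(s)$ is a product of constant matrices, of size polynomial in $d$, and two diagonal matrices with entries
\[ \mathcal W_m(u)=\frac{2^{1-u}\pi\,\Gamma(u)}{\Gamma\bigl(\frac{1+u+m}2\bigr)\Gamma\bigl(\frac{1+u-m}2\bigr)},\qquad u=3s\pm\mu,\quad|m|\le d, \]
where $\mu$ is the spectral parameter of $\pi_1$. Note that $\Re\mu\in\frac12\Z$.

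The integral representation in \cite[Section 2.3]{But} shows that $\mathcal W_m(u)\ll1$ for $\Re u\ge1$, and
\[ \mathcal W_m(u)=\frac{(1+u)^2-m^2}{u(u+1)}\,\mathcal W_m(u+2). \]
Fix $0<\eta<\frac16$. It follows that $\mathcal M^d(s)$ is polynomially bounded in both $d$ and $s$ on the line $\Re s=-\frac12-\eta$.

Put $\widetilde\Xi(g)=\Xi({}^tg^{-1})$. Let $\cN(\Xi)$ be the supremum of
\[ |\cZ_s(\rho(k)\Xi,\phi)|+|\cZ_s(\rho(k)\widetilde\Xi,\phi)| \]
over $\Re s=\frac12+\eta$, $k\in SO(3,\R)$ and $\|\phi\|_\infty\le1$. Multiply the left side of \eqref{eq:EisUnfold} by $L(1+3s,\pi_1)$. The product is entire, and for some $C$ it is
\[ \ll(1+d)^C(1+|s|)^C\cN(\Xi) \]
on both lines $\Re s=\pm(\frac12+\eta)$. On the right line this follows from \eqref{eq:EisUnfold}, and on the left line from \eqref{eq:FE} and \eqref{eq:EisUnfold} for $\widetilde\Xi$. By Phragm\'en--Lindel\"of, the bound holds between the lines.

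Let $\Omega$ be the Casimir operator of $SO(3,\R)$, which acts on $E^d$ by $d(d+1)$. Moving powers of $1+\Omega$ onto $\Xi$ gains any power of $1+d$. By the Peter--Weyl theorem and $SO(2,\R)$-equivariance,
\[ c\,\cZ_s(\Xi,\phi_m)=\sum_{d\ge|m|}(2d+1)\int\Xi(g)E^d_{m,m}(g,s)\,dg. \]
Finally, $1/L(1+3s,\pi_1)$ is bounded on $\Re s\ge\sigma>0$. Expanding $\phi$ in the $\phi_m$, we conclude the following.

\begin{prop}\label{prop:convex}
For unramified $\Xi$, the function $\cZ_s(\Xi,\phi)$ continues holomorphically to $\Re s>0$. There is an integer $C$ such that, for $0<\sigma\le\Re s\le\frac12+\eta$,
\[ \cZ_s(\Xi,\phi)\ll(1+|s|)^C\,\cN\bigl((1+\Omega)^C\Xi\bigr)\,\|\phi\|_2. \]
Both $C$ and the implied constant depend only on $\pi_1$, $\sigma$ and $\eta$.
\end{prop}

\subsection{Reduction to level one}
Fix a prime $p$. Let $\xi\in\pi_{2,p}$ and $\xi'\in\pi_{3,p}$ be the unramified vectors, and write
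\[ \tau=\lambda_1(p),\quad\lambda=\lambda_2(p),\quad\lambda'=\lambda_3(p),\quad L_p=(1-\tau p^{-1-3s}+p^{-2-6s})^{-1}. \]
Let $\cP$ be the average over $U_2(p^{-1}\Z_p)$. On $G_2(\Q_p)$, it multiplies a Whittaker function by the indicator of $e_2g\in p\Z_p^2$, which is the condition $p\mid m_2$. So using the vector
\begin{equation}\label{eq:sieved}
\xi\otimes\xi'-\cP\xi\otimes\cP\xi'
\end{equation}
at $p$ restricts the sum in \eqref{eq:identity} to $p\nmid m_2$. We now replace it by an unramified vector.

For $f,f'\in\pi_{2,p}\otimes\pi_{3,p}$, write $f\equiv f'$ if they give the same value of $\cZ_s$, for every $\phi$ and every choice of components at the other places. This relation depends on $s$. Put $z=\diag(p,p,1)$, and let $h$ run over representatives of the $p+1$ left cosets in $G_2(\Z_p)\diag(p,1)G_2(\Z_p)$. Changes of variable in $\cZ_s$ give
\begin{equation}\label{eq:rels}
uf\equiv f\quad(u\in U_2(\Q_p)),\qquad zf\equiv p^{2s-1}f,\qquad\sum_hhf\equiv\tau p^sf,
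\end{equation}
the last for $f$ fixed by $G_2(\Z_p)$.

\subsubsection{The building}
A vertex is a homothety class of lattices in $\Q_p^3$, and $o$ is the class of $\Z_p^3$. An edge $e=(\Lambda,\Lambda')$ is given by lattices $\Lambda\supset\Lambda'$ of index $p$. The group $G_3(\Q_p)$ acts transitively on edges. For an unramified vector $f$, put $f_{go}=gf$ and
\[ f_e=\sum_{\Lambda'\supsetneq\Lambda''\supsetneq p\Lambda}f_{\Lambda''}, \]
a sum of $p+1$ terms.

The lattices strictly between $po$ and $o$ are the lines $\ell$ (of index $p$) and the points $x$ (of index $p^2$) of a projective plane. They give edges $(o,\ell)$ and $(x,o)$, and an edge $(\ell,x)$ whenever $x\in\ell$. The Hecke relations read
\[ \sum_\ell\xi_\ell=p\lambda\xi,\qquad\sum_x\xi_x=p\bar\lambda\xi. \]

Let $\ell_0=z^{-1}o$ and $e_0=(o,\ell_0)$. The point $zo$ lies off $\ell_0$. The lines through it are the $ho$, and $ho$ meets $\ell_0$ in $z^{-1}ho$. The group $U_2(\Z_p)$ acts by translations on the affine plane complementary to $\ell_0$. In particular,
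\[ z\cP\xi=p^{-2}\sum_{x\notin\ell_0}\xi_x=p^{-2}(p\bar\lambda\xi-\xi_{e_0}), \]
and so
\begin{equation}\label{eq:PP}
\cP\xi\otimes\cP\xi'\equiv p^{-3-2s}(p\bar\lambda\xi-\xi_{e_0})\otimes(p\bar\lambda'\xi'-\xi'_{e_0}).
\end{equation}

\subsubsection{Sums over edges}
Let $Y_e$ be a family of vectors indexed by the edges, with $gY_e=Y_{ge}$. The three sums
\[ \Sigma_1=\sum_\ell Y_{(o,\ell)},\qquad\Sigma_2=\sum_xY_{(x,o)},\qquad\Sigma_3=\sum_{x\in\ell}Y_{(\ell,x)} \]
are unramified; here and below, a sum over $x\in\ell$ runs over all incident pairs. Put $Y'=\sum_hY_{(o,ho)}$ and $Y''=\sum_hY_{(ho,zo)}$. Sorting the terms by their position relative to $\ell_0$ and applying \eqref{eq:rels} gives
\begin{align*}
\Sigma_1&\equiv Y_{e_0}+pY',\\
\Sigma_2&\equiv p^{1+2s}Y_{e_0}+p^{1-2s}Y'',\\
\Sigma_3&\equiv p^2Y''+p^{1-2s}Y'+\tau p^{1+s}Y_{e_0}.
\end{align*}
The terms of the last line come from $x\notin\ell_0$, from $\ell=\ell_0$, and from $x\in\ell_0\ne\ell$. Eliminating $Y'$ and $Y''$, we obtain
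\begin{equation}\label{eq:elim}
L_p^{-1}Y_{e_0}\equiv p^{-2-6s}\Sigma_1+p^{-1-2s}\Sigma_2-p^{-2-4s}\Sigma_3.
\end{equation}

We will express everything through the four unramified vectors
\begin{align*}
F_0&=\xi\otimes\xi',&F_1&=p^{-3}\sum_{x\in\ell}\xi_\ell\otimes\xi'_x,\\
F_2&=p^{-3}\sum_{x\in\ell}\xi_x\otimes\xi'_\ell,&F_3&=p^{-5}\sum_{x\in\ell}\xi_{(\ell,x)}\otimes\xi'_{(\ell,x)}.
\end{align*}
By \eqref{eq:rels}, we have $\sum_\ell(F_0)_\ell\equiv p\beta_+F_0$ and $\sum_x(F_0)_x\equiv p\beta_-F_0$, where $\beta_\pm=p^{\mp2s}+\tau p^{\pm s}$.

First take $Y_{(\Lambda,\Lambda')}=\xi_\Lambda\otimes\xi'_{(\Lambda,\Lambda')}$. Then $\Sigma_1=p(p+1)\bar\lambda'F_0$ and $\Sigma_2=p^3F_2$. For $\Sigma_3$, fix $\ell$. In the projective plane of $\ell/p\ell$, the points $x$ of $\ell$ become the lines through the point $po$. So the sum of $\xi'_{(\ell,x)}$ over these $x$ is $p\bar\lambda'\xi'_\ell+p\xi'$, and $\Sigma_3\equiv p^2(\bar\lambda'\beta_++\lambda)F_0$. Thus \eqref{eq:elim} becomes
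\begin{equation}\label{eq:one}
L_p^{-1}\,\xi\otimes\xi'_{e_0}\equiv p^{2-2s}F_2+\bigl(\bar\lambda'p^{-1-6s}-\tau\bar\lambda'p^{-3s}-\lambda p^{-4s}\bigr)F_0.
\end{equation}
The same formula holds for $\xi_{e_0}\otimes\xi'$, with $F_1$ in place of $F_2$ and with $\lambda,\lambda'$ exchanged.

Next take $Y_e=\xi_e\otimes\xi'_e$. Two distinct points lie on one line, and a single point lies on $p+1$ lines. Hence $\Sigma_1\equiv p^2(\bar\lambda\bar\lambda'+\beta_-)F_0$, and dually $\Sigma_2\equiv p^2(\lambda\lambda'+\beta_+)F_0$. Since $\Sigma_3=p^5F_3$,
\begin{equation}\label{eq:two}
L_p^{-1}\,\xi_{e_0}\otimes\xi'_{e_0}\equiv\bigl(p^{1-2s}(\lambda\lambda'+\beta_+)+p^{-6s}(\bar\lambda\bar\lambda'+\beta_-)\bigr)F_0-p^{3-4s}F_3.
\end{equation}

Insert \eqref{eq:one} and \eqref{eq:two} in \eqref{eq:PP}. For $\Re s\ge0$ we have $L_p\ll1$, and $\frac57+\frac7{64}<\frac67$. This gives the following.

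\begin{prop}\label{prop:levelone}
For $\Re s>\frac12$, the vector \eqref{eq:sieved} is equivalent to $F_p(s)=\sum_{i=0}^3c_i(s)F_i$, where
\[ c_1=L_p\bar\lambda'p^{-4s},\qquad c_2=L_p\bar\lambda p^{-4s},\qquad c_3=L_pp^{-6s}. \]
All four coefficients are holomorphic on $\Re s\ge0$, and there
\[ c_0=1-\bar\lambda\bar\lambda'p^{-1-2s}+O(p^{-8/7}). \]
\end{prop}

\subsection{The edge of the critical strip}
We now hold the coefficients $c_i(s)$ fixed, and estimate $\cZ_{s'}$ on $F_p(s)$ for an independent variable $s'$ with $\Re s'=\frac12+\eta$. For $\varphi\in\pi_2$ and $\varphi'\in\pi_3$ of any level, Cauchy--Schwarz gives
\begin{equation}\label{eq:CS}
|\cZ_{s'}(\varphi\varphi',\phi)|\le\|\phi\|_\infty\|\varphi\|_\eta\|\varphi'\|_\eta,
\end{equation}
where
\[ \|\varphi\|_\eta^2=\int_{[G_2]}\int_{[U_2]}|\varphi(ug)|^2|\det g|^\eta\,du\,dg=\int_{\cU_2(\A)\backslash G_2(\A)}|W_\varphi(g)|^2|\det g|^\eta\,dg. \]
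This is a product of local Hilbert norms. The local integral for $\xi$ is
\[ \sum_{i,j\ge0}|A_2(p^i,p^j)|^2p^{-(i+2j)(1+\eta)}. \]
It lies between $1$ and an absolute constant, even for $\eta=0$. For $\eta>0$ the product over $p$ converges, by \eqref{eq:RS}. We may therefore rescale the local norms so that $\|\xi\|_\eta=\|\xi\|_0=1$.

We need three local estimates. They hold equally for $\xi'$.

First, the norm $\|\cdot\|_0$ is invariant under $G_3(\Q_p)$, by Bernstein's theorem \cite{Ber}. Counting incidences gives
\[ \sum_\ell\|\xi_{(o,\ell)}\|_0^2=\Bigl\|\sum_x\xi_x\Bigr\|_0^2+p\sum_x\|\xi_x\|_0^2. \]
The terms on the left are all equal, so $\|\xi_e\|_0^2\le|\lambda|^2+p\ll p$ for every edge $e$.

Second, every vector appearing in $F_1,F_2,F_3$ is fixed by the principal congruence subgroup of level $p^2$, and so is $\xi_{e_0}$. The Whittaker function of such a vector is supported in $|\det g|\le p^6$ on $G_2(\Q_p)$. Therefore
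\begin{equation}\label{eq:norms}
\|\xi_x\|_\eta,\ \|\xi_\ell\|_\eta\ll p^{3\eta},\qquad\|\xi_{e_0}\|_\eta,\ \|\xi_{(\ell,x)}\|_\eta\ll p^{\frac12+3\eta}.
\end{equation}

Third, $\xi_{e_0}=\sum_hz^{-1}h\xi$ is nearly orthogonal to $\xi$. By \eqref{eq:Shintani}, their inner product before rescaling is
\[ p\sum_{i,j\ge0}\bigl(A_2(p^{i-1},p^j)+A_2(p^{i+1},p^{j-1})\bigr)\overline{A_2(p^i,p^j)}\,p^{-(i+2j)(1+\eta)}. \]
The Satake parameters have moduli $R,1,R^{-1}$, with $1\le R\le\min(p^{5/14},2+|\lambda|)$. Hence $|A_2(p^i,p^j)|\le(i+j+1)^3R^{i+j}$. The term $i=j=0$ vanishes, and summing the others gives
\begin{equation}\label{eq:orth}
\ang{\xi_{e_0},\xi}_\eta\ll R\ll1+|\lambda|.
\end{equation}

Give $\pi_{2,p}\otimes\pi_{3,p}$ the projective norm, which is the infimum of $\sum\|f\|_\eta\|f'\|_\eta$ over all expressions $\sum f\otimes f'$. Error terms below are measured in this norm, and $\equiv$ refers to $s'$.

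In the sum defining $F_1$, the terms with $x\notin\ell_0$ are together equivalent to $p^2z(\xi_{e_0}\otimes\xi')$. There are only $(p+1)^2$ other terms. The same applies to $F_2$, and $F_3$ has $O(p^3)$ terms. Put $\omega=p^{2s'-2}\xi_{e_0}$ and $\omega'=p^{2s'-2}\xi'_{e_0}$. Then \eqref{eq:rels} and \eqref{eq:norms} give
\[ F_1\equiv\omega\otimes\xi'+O(p^{-1+6\eta}),\qquad F_2\equiv\xi\otimes\omega'+O(p^{-1+6\eta}),\qquad F_3=O(p^{-1+6\eta}). \]
By \eqref{eq:norms} and \eqref{eq:orth},
\begin{equation}\label{eq:omega}
\|\omega\|_\eta^2\ll p^{-1+10\eta},\qquad\ang{\omega,\xi}_\eta\ll(1+|\lambda|)p^{-1+2\eta}.
\end{equation}

The triangle inequality would lose about $p^{-1/2}$ from $\omega$, which is not summable over $p$. We instead absorb $\omega$ and $\omega'$ into one pure tensor:
\begin{align*}
F_p(s)\equiv{}&(\xi+c_1\omega)\otimes(\xi'+c_2\omega')-c_1c_2\,\omega\otimes\omega'+(c_0-1)F_0\\
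&+O\bigl((|c_1|+|c_2|+|c_3|)p^{-1+6\eta}\bigr).
\end{align*}
The first term has norm at most $\frac12\|\xi+c_1\omega\|_\eta^2+\frac12\|\xi'+c_2\omega'\|_\eta^2$, and we expand these squares using \eqref{eq:omega}. Suppose $\Re s=\sigma$ with $0<\sigma<\frac12$, and take $\eta=\sigma/5$. By Proposition \ref{prop:levelone}, $F_p(s)$ is equivalent to a vector of projective norm at most
\begin{equation}\label{eq:Euler}
1+O\bigl((1+|\lambda|^2+|\lambda'|^2)p^{-1-2\sigma}+p^{-8/7}\bigr).
\end{equation}

The product of \eqref{eq:Euler} over all $p$ converges, by \eqref{eq:RS}. Projective norms are submultiplicative over the places, so \eqref{eq:CS} gives a bound independent of the set of primes used. The map $g\mapsto{}^tg^{-1}$ replaces $\pi_2,\pi_3$ by their contragredients and exchanges points with lines. It exchanges $F_1$ with $F_2$ and preserves $F_0$ and $F_3$. As only the upper bounds for $|c_0-1|$, $|c_1|+|c_2|$ and $|c_3|$ were used, the same estimate holds on the dual side. We have shown the following.

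\begin{prop}\label{prop:edge}
Let $\Re s=\sigma\in(0,\frac12)$ and $\eta=\sigma/5$. For squarefree $q$, let $\Xi_{q,s}$ have the component $\varphi_\infty\otimes\varphi'_\infty$ at the real place, $F_p(s)$ at $p\mid q$, and $F_0$ at the other primes. Then
\[ \cN(\Xi_{q,s})\le\nu(\varphi_\infty)\nu'(\varphi'_\infty), \]
for continuous seminorms $\nu,\nu'$ which do not depend on $q$ or on the imaginary part of $s$.
\end{prop}

\subsection{The shifted convolution}
Fix $0<\sigma<\frac12$. For $v_\infty\in\cV$ and squarefree $q$, let $v_q$ have the real component $v_\infty$ and the component \eqref{eq:sieved} in $\pi_{2,p}\otimes\pi_{3,p}$ for each $p\mid q$. Let all its other components be unramified.

Suppose first that $v_\infty$ is a pure tensor. By Proposition \ref{prop:levelone}, we may replace $\Xi$ by $\Xi_{q,s}$ in \eqref{eq:Mellin}. For fixed $q$, this is a finite combination of unramified functions, with coefficients holomorphic and bounded on $\Re s\ge0$. Proposition \ref{prop:convex} therefore allows us to move the contour to $\Re s=\sigma$.

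On that line we apply Proposition \ref{prop:convex} to $\Xi_{q,s}$ itself. The vector $(1+\Omega)^C(\varphi_\infty\otimes\varphi'_\infty)$ is a finite sum of pure tensors of derivatives, and Proposition \ref{prop:edge} applies to each. Since $\widetilde w$ decays rapidly, we obtain
\[ |I(v_q,X)|\le X^\sigma\nu_\sigma(v_\infty), \]
with a continuous seminorm $\nu_\sigma$ independent of $q$ and $X$. By continuity, the bound extends to all of $\cV$.

Now take the $v_\infty$ of Proposition \ref{prop:test}. Then, uniformly in $q$,
\[ \sum_{(m_2,q)=1}T(m_2)=2X\,I(v_q,X)\ll X^{1+\sigma}. \]
For a given $X$, only finitely many $T(m_2)$ are nonzero. If $q$ is the product of all primes up to a sufficiently large bound, the left side is $T(1)=S(X)$. This proves Theorem \ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{BBMZ}
S.~Baier, T.~D. Browning, G.~Marasingha, and L.~Zhao, \emph{Averages of shifted convolutions of $d_3(n)$}, Proc. Edinb. Math. Soc. \textbf{55} (2012), 551--576.

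\bibitem{Ber}
J.~Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-Archimedean case)}, Lecture Notes in Math., vol. 1041, Springer, 1984, pp.~50--102.

\bibitem{BZ}
I.~N. Bernstein and A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups. I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 441--472.

\bibitem{BB}
V.~Blomer and F.~Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. \textbf{174} (2011), 581--605.

\bibitem{But}
J.~Buttcane, \emph{Higher weight on $GL(3)$, I: The Eisenstein series}, Forum Math. \textbf{30} (2018), 681--722. Section numbers refer to the preprint dated 10 January 2017.

\bibitem{CLMR}
V.~Chandee, X.~Li, K.~Matom\"aki, and M.~Radziwi{\l}{\l}, \emph{The sixth moment of Dirichlet $L$-functions at the central point}, preprint, 2024.

\bibitem{CIS}
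J.~B. Conrey, H.~Iwaniec, and K.~Soundararajan, \emph{The sixth power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. \textbf{22} (2012), 1257--1288.

\bibitem{DGH}
A.~Diaconu, D.~Goldfeld, and J.~Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. \textbf{139} (2003), 297--360.

\bibitem{DM}
J.~Dixmier and P.~Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. \textbf{102} (1978), 307--330.

\bibitem{Gin}
D.~Ginzburg, \emph{Classification of some global integrals related to groups of type $A_n$}, J. Number Theory \textbf{165} (2016), 169--202.

\bibitem{HS}
M.~Harun and S.~K. Singh, \emph{Shifted convolution sum with weighted average: $GL(3)\times GL(3)$ setup}, arXiv:2501.03679.

\bibitem{HKLW}
T.~A. Hulse, C.~I. Kuan, D.~Lowry-Duda, and A.~Walker, \emph{Triple correlation sums of coefficients of cusp forms}, arXiv:1911.09216.

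\bibitem{Iwa}
H.~Iwaniec, \emph{Spectral methods of automorphic forms}, second ed., American Mathematical Society, 2002.

\bibitem{Jac}
H.~Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math., vol. 489, American Mathematical Society, 2009, pp.~57--172.

\bibitem{JS}
H.~Jacquet and J.~A. Shalika, \emph{On Euler products and the classification of automorphic representations. I}, Amer. J. Math. \textbf{103} (1981), 499--558.

\bibitem{JL}
D.~Jiang and B.~Liu, \emph{On Fourier coefficients of automorphic forms of $GL(n)$}, Int. Math. Res. Not. (2013), no.~17, 4029--4071.

\bibitem{Kos}
V.~P. Kostov, \emph{The Deligne--Simpson problem: a survey}, J. Algebra \textbf{281} (2004), 83--108.

\bibitem{Lu}
G.~L\"u, \emph{Note on triple correlations of Fourier coefficients of cusp forms}, arXiv:1704.05968.

\bibitem{MW89}
C.~M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 605--674.

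\bibitem{MW95}
C.~M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem{Mun}
R.~Munshi, \emph{Shifted convolution sums for $GL(3)\times GL(2)$}, Duke Math. J. \textbf{162} (2013), 2345--2362.

\bibitem{PP}
R.~Pal and S.~Pal, \emph{On shifted convolution sums of $GL(3)$-Fourier coefficients with an average over shifts}, arXiv:2510.15799.

\bibitem{Shi}
T.~Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $GL_n$ over $P$-adic fields}, Proc. Japan Acad. \textbf{52} (1976), 180--182.

\bibitem{VT}
A.~I. Vinogradov and L.~A. Takhtadzhyan, \emph{Theory of the Eisenstein series for the group $SL(3,\mathbf R)$ and its application to a binary problem. I}, Zap. Nauchn. Sem. LOMI \textbf{76} (1978).

\bibitem{Wil}
J.~R. Wilton, \emph{A note on Ramanujan's arithmetical function $\tau(n)$}, Proc. Cambridge Philos. Soc. \textbf{25} (1929), 121--129.

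\end{thebibliography}

\end{document}
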